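\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newcommand{\RR}{\mathbb R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\Si}{\Sigma}
\newcommand{\ee}{\epsilon}
\newcommand{\Na}{\nabla}
\newcommand{\bN}{\bar\nabla}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{On Ilmanen's multiplicity-one conjecture for mean curvature flow in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
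\maketitle

\begin{abstract}
In this paper, we prove that the tangent flows at the first singular time of a closed smooth embedded mean curvature flow in $\RR^{n+1}$, $n\ge2$, have multiplicity one in each of three situations: the flow is invariant under a product of three rotation groups; its second fundamental form is of type-$I$ in $L^p$ for some $p>2$; or its Morse index stays locally bounded. No bound on the mean curvature is assumed, and every flow in $\RR^3$ satisfies the first condition. As a corollary, for $n\le6$ the tangent flows at a point are all smooth with multiplicity one if and only if the index stays locally bounded along the rescaled flow.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M_t\subset\RR^{n+1}$, $0\le t<T$, be closed smooth embedded hypersurfaces moving by
\begin{equation}
\frac{\partial\mathbf x}{\partial t}=\vec H,
\end{equation}
where $n\ge2$ and $T$ is the first singular time. We write $H=|\vec H|$, and $A$ for the second fundamental form. Li and Wang \cite{LW2} proved that the tangent flows at time $T$ have multiplicity one if $n=2$ and $H\le\Lambda/\sqrt{T-t}$. We prove a theorem for all $n$ which contains theirs and does not require a bound on $H$.

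\subsection{Singularities of mean curvature flow}

Fix $x_0\in\RR^{n+1}$. A \emph{blow-up sequence} at $(x_0,T)$ is a sequence of flows
\begin{equation}\label{eq:blow}
M^i_t=r_i^{-1}(M_{T+r_i^2t}-x_0),\qquad r_i\to0.
\end{equation}
By Huisken's monotonicity formula \cite{Hu}, a subsequence converges weakly to a \emph{tangent flow} $\sqrt{-t}\,\Si_\infty$, where $\Si_\infty$ is an integral varifold with $\vec H=-x^\perp/2$; see \cite{Il,Wh97}. We denote by $\reg\Si_\infty$ the set of points near which its support is a smooth embedded hypersurface, and by $\sing\Si_\infty$ the rest of the support.

Ilmanen \cite{Il} showed that $\sing\Si_\infty$ is empty when $n=2$. For mean convex flows, White \cite{Wh03} obtained both smoothness and multiplicity one in every dimension. On the other hand, the Simons cone is a tangent flow in the examples of Vel\'azquez \cite{Ve}, so singular points must be allowed when $n\ge7$.

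\subsection{The multiplicity-one conjecture and the main theorems}

Ilmanen \cite{Il,Il2} conjectured multiplicity one for surfaces, and smoothness for $n\le6$. We consider the two questions together.

\begin{conj}\label{conj}
Every tangent flow at the first singular time of a closed smooth embedded mean curvature flow in $\RR^{n+1}$ has multiplicity one, and it is smooth if $n\le6$.
\end{conj}

After the work of Li and Wang \cite{LW1,LW2}, the case $n=2$ was settled by Bamler and Kleiner \cite{BK}, who also treat later singular times and general blow-up limits. Sun, Wang and Xue \cite{SWX} have given another proof at the first singular time.

For $n\ge3$, the closest results are the following two. Han \cite{Han} assumed that $H$ and the Morse index of $\Delta+|A|^2$ are both uniformly bounded, and proved that the tangent flows are stable minimal cones of multiplicity one. Han and Wang \cite{HW1,HW2} assumed that $\sup_t\int_{M_t}|A|^n<\infty$, and proved that the tangent flow at a singular point is a smooth closed self-shrinker of multiplicity one. Neither hypothesis allows a cylindrical singularity.

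To state our theorem, let $\Si_\tau=e^{\tau/2}(M_{T-e^{-\tau}}-x_0)$ be the rescaled flow. We consider three conditions.

\begin{enumerate}
\item[(A)] \emph{Symmetry.} There is a splitting $\RR^{n+1}=\RR^{n_1}\times\RR^{n_2}\times\RR^{n_3}$ with $n_j\ge1$ such that $M_0$ is invariant under $G=SO(n_1)\times SO(n_2)\times SO(n_3)$. We write $x=(x^{(1)},x^{(2)},x^{(3)})$.
\item[(B)] \emph{Type-$I$ curvature in $L^p$.} There is $p>2$ such that, for every $R>0$ and some $\Lambda=\Lambda(R)\ge0$,
\[
\limsup_{\tau\to\infty}\int_\tau^{\tau+1}\!\!\int_{\Si_s\cap B_R}(|A|-\Lambda H)_+^p\,d\mu\,ds<\infty.
\]
\item[(C)] \emph{Locally bounded index.} For every $R>0$ there is $\Lambda\ge0$ such that the number of Dirichlet eigenvalues of $-\Delta-|A|^2$ on $\Si_\tau\cap B_R$ below $-\Lambda$ stays bounded as $\tau\to\infty$.
\end{enumerate}

\begin{theo}\label{theo:main}
Let $\{M_t\}_{0\le t<T}$ be a closed smooth embedded mean curvature flow in $\RR^{n+1}$, $n\ge2$, which satisfies one of (A), (B), (C) at $(x_0,T)$. Then every tangent flow $\sqrt{-t}\,\Si_\infty$ at $(x_0,T)$ has multiplicity one, and the convergence to it is smooth away from $\sqrt{-t}\,\sing\Si_\infty$. Moreover:
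\begin{enumerate}
\item[(1)] Under (A), $\sing\Si_\infty$ lies in the union of those axes $\{x^{(j)}=0\}$ for which $n_j\ge2$ and $x_0^{(j)}=0$.
\item[(2)] Under (B), $\mathcal H^{n-p}(\sing\Si_\infty)=0$ if $p<n$, and $\sing\Si_\infty=\emptyset$ if $p\ge n$.
\item[(3)] Under (C), $\sing\Si_\infty$ has Hausdorff dimension at most $n-7$, and it is empty if $n\le6$.
\end{enumerate}
\end{theo}

When $n=2$, the group $G$ is trivial and (A) always holds. Thus Theorem \ref{theo:main} contains the main theorem of \cite{LW2} and the first-singular-time case of \cite{BK}. Its new content is for $n\ge3$.

\begin{itemize}
\item Part (1) has no curvature hypothesis. It covers all flows invariant under $SO(n-1)$ acting on $\RR^{n-1}\times\RR^2$, for example every flow in $\RR^4$ which is rotationally symmetric about a $2$-plane.
\item Part (2) lowers the exponent in the multiplicity-one theorem of \cite{HW2} from $n$ to any $p>2$, and the bound is needed only locally and on average in time. Condition (B) holds for every $p$ if the scalar curvature $H^2-|A|^2$ is at least $-\Lambda/(T-t)$. It also holds for mean convex flows, where $|A|\le CH$.
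\item Part (3) removes the mean curvature bound from the multiplicity-one theorem of \cite{Han}, and uses the index only locally.
\end{itemize}

We do not prove Conjecture \ref{conj} in general. In particular, for $n\ge3$ we do not know whether a type-$I$ bound on $H$ alone is enough. However, for $n\le6$ condition (C) is necessary as well as sufficient.

\begin{cor}\label{cor:iff}
The tangent flows at $(x_0,T)$ are all smooth with multiplicity one if and only if (B) holds with $p=\max\{n,3\}$. For $n\le6$, this is also equivalent to (C).
\end{cor}

We also obtain a version of the blow-up result for $H$ in \cite{LW2}.

\begin{cor}\label{cor:H}
Let $(x_0,T)$ be a singular point. Assume that $n\le6$ and (C) holds, or that (B) holds with $p\ge n$. Then $\limsup_{t\to T}\sqrt{T-t}\,\max_{M_t}H>0$.
\end{cor}

\subsection{Outline of the proof}

\emph{Step 1. A separation function.} We define a length $\fs>0$ on $M_t$, comparable to the radius of the largest pair of tangent balls that miss $M_t$. We show that
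\[
(\partial_t-\Delta)\sqrt\fs\ge-C|A|^3\fs^{3/2}
\]
on the whole flow. No decomposition into sheets is needed, and the error is cubic in $|A|$.

\medskip
\emph{Step 2. Persistence of the separation.} Suppose that $\fs\ge\ell$ on most of a parabolic cylinder of radius $r$, and that the error is negligible. One De Giorgi step gives $\fs\ge\ell/4$ on most of the cylinder of radius $r/8$. So the sheets cannot approach each other faster than the flow shrinks, and the multiplicity is one.

\medskip
\emph{Step 3. Estimate of the error.} Under (B) the error tends to zero directly. Under (A) and (C) we show that it is carried by \emph{necks}, that is, by smooth and almost static pieces of curvature about $1/\ell$. Under (A) the necks have small capacity. Under (C) they carry no curvature in the limit.

\subsection{Relation with earlier methods}

Bamler and Kleiner \cite{BK} introduced the use of a separation function as a supersolution, and the idea of cutting off a neck at its own scale. Our function is a variant of the inscribed curvature of Andrews \cite{An}, and its gradient term goes back to Brendle \cite{Br}. Tangent-ball radii also appear in \cite{LW2} and in a sketch in the introduction of \cite{HW2}. We make two changes. Adding the interior and exterior curvatures improves the gradient term. Flattening the balls at their far poles turns the usual quadratic error into a cubic one.

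Logarithmic cutoffs around necks are used in \cite{LW2}. Lemma \ref{lem:count} is a form of Allard's strong constancy lemma \cite{Al86}, and the slicing in Lemma \ref{lem:book} follows an idea of Tonegawa and Wickramasekera \cite{TW}. For the propagation of flatness in Proposition \ref{prop:index}, compare \cite{BCW}.

\subsection{List of notations}

\begin{itemize}
\item $\nu$: the outward unit normal. We put $A(X,Y)=\langle\bN_XY,\nu\rangle$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$.
\item $\Na,\bN$: the tangential and ambient gradients. Also $\Box=\partial_t-\Delta$.
\item $\mu_t$: the area measure. For a space-time set $E$, $\iint_E f$ is the integral of $f$ over $E$ against $d\mu_t\,dt$, and $|E|=\iint_E1$.
\item $N$: a bound for the area ratios, so that $\mu_t(B_r(x))\le Nr^n$. It exists by \cite{Hu}.
\item $P_r=B_r\times(-r^2,0)$ and $P^\ee=\bar B_1\times[-1,-\ee]$.
\item $|\bN\zeta|,|\partial_t\zeta|$: for an ambient Lipschitz function $\zeta$, its upper semicontinuous local Lipschitz constants in space and in time.
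\item $\fs$: the separation function, see Definition \ref{defi:s}.
\item $w,Q_\ell$: the truncated separation and its error, see \eqref{eq:wQ}.
\item $V(r,\ell),\cE_\ee(\ell)$: see \eqref{eq:V} and \eqref{eq:cost}.
\end{itemize}

\subsection{The organization}

Section \ref{sec:sep} studies the separation function, and Section \ref{sec:crit} derives a criterion for multiplicity one. Section \ref{sec:neck} localizes the error to the necks. Section \ref{sec:tame} checks the criterion under (A) and (C), and Section \ref{sec:proof} completes the proofs. Appendix \ref{app:A} states the results that we quote. Appendix \ref{app:B} proves three lemmas about hypersurfaces.

\section{The separation function}\label{sec:sep}

In this section, $M_t$ is any closed smooth embedded mean curvature flow.

\subsection{Definition and first properties}

Let $a\in(0,\frac1{12}]$ be a small absolute constant, to be fixed in the proof of Proposition \ref{prop:evol}. Choose a smooth concave function $\phi$ on $[-1,1]$ with
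\[
\phi(c)=c\ \text{ for }c\le1-2a,\qquad \phi'(c)=0\ \text{ for }c\ge1-a,\qquad|\phi''|\le2/a.
\]

\begin{defi}\label{defi:s}
For distinct points $x,y\in M_t$, let
\[
k_\pm(x,y)=\frac2{|y-x|}\,\phi\Big(\pm\frac{\langle y-x,\nu(x)\rangle}{|y-x|}\Big),\qquad
\kappa_\pm(x)=\max\Big\{0,\sup_{y\ne x}k_\pm(x,y)\Big\}.
\]
Put $\kappa=\kappa_++\kappa_-$. The separation function is $\fs=1/\kappa$.
\end{defi}

Since $M_t$ is compact and embedded, $0<\fs<\infty$. Letting $y\to x$ gives $-\kappa_-\le\lambda_j\le\kappa_+$. Together with $\phi(c)\ge c/2$ for $c\ge0$, this yields
\begin{equation}\label{eq:basic}
|A|\,\fs\le\sqrt n,\qquad|\langle y-x,\nu(x)\rangle|\le\frac{|y-x|^2}{\fs(x)}\quad\text{for }x,y\in M_t.
\end{equation}
So the two open balls of radius $\fs(x)/2$ tangent to $M_t$ at $x$ do not meet $M_t$.

\begin{lem}\label{lem:dens}
If $r\le\sigma/12$, then $\mu_t(B_r(z)\cap\{\fs\ge\sigma\})\le(1+Cr/\sigma)\,\omega_nr^n$ for every $z\in\RR^{n+1}$.
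\end{lem}

\begin{proof}
Let $x,y$ lie in this set. The inner tangent ball of radius $\sigma/2$ at one of the two points is disjoint from the outer one at the other. Hence $|y-x\pm\frac\sigma2(\nu(x)+\nu(y))|\ge\sigma$. Adding the squares of these two inequalities gives $|\nu(x)-\nu(y)|\le2|x-y|/\sigma$.

Let $\nu_*$ be the normal at one point of the set. By \eqref{eq:basic}, $|\langle y-x,\nu_*\rangle|\le6r|y-x|/\sigma$. So the projection to $\nu_*^\perp$ is injective on the set. Its Jacobian is at least $1-4r/\sigma$, and its image lies in a disk of radius $r$.
\end{proof}

\subsection{The evolution inequality}

\begin{prop}\label{prop:evol}
The functions $\kappa_\pm$ are locally semiconvex in space-time, and almost everywhere
\begin{equation}\label{eq:evol}
\Box\sqrt\fs\ge-C|A|^3\fs^{3/2}.
\end{equation}
\end{prop}

\begin{proof}
Near the diagonal, $k_\pm=\pm2\langle y-x,\nu\rangle/|y-x|^2$. If we write $y=x+\varrho\omega$ in a chart, with $\omega\in S^{n-1}$, this expression is smooth in $(x,t,\varrho,\omega)$ up to $\varrho=0$. Thus $\kappa_\pm$ is locally a supremum of functions of $(x,t)$ with uniformly bounded $C^2$ norms. So it is semiconvex, and by Alexandrov's theorem it has a second order expansion almost everywhere.

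Fix a point $(x,t)$ where both functions have such an expansion. In a principal frame, put $d^\pm_j=\kappa_\pm\mp\lambda_j+\kappa/12>0$. We claim that
\begin{equation}\label{eq:claim}
\Box\kappa_\pm+\frac74\sum_j\frac{(\Na_j\kappa_\pm)^2}{d^\pm_j}\le C|A|^3.
\end{equation}
Since $d^+_j+d^-_j=\frac76\kappa$, the claim and the Cauchy--Schwarz inequality give
\[
\Box\kappa\le C|A|^3-\frac32\,\frac{|\Na\kappa|^2}{\kappa},
\]
which is \eqref{eq:evol}.

By symmetry we treat only $\kappa_+$. Write $k=\kappa_+(x,t)$ and $d_j=d_j^+$. It suffices to find a smooth function $f\le\kappa_+$, with $f(x,t)=k$, which satisfies \eqref{eq:claim} at $(x,t)$. If $k=0$ we take $f=0$, so assume $k>0$.

\medskip
\emph{Step 1. The supremum is not attained.} Then $k=\lambda_n$. Let $E$ be the eigenspace of $\lambda_n$. Along the geodesic with unit initial velocity $v\in E$,
\[
k_+(x,\exp_xsv)=\lambda_n+\tfrac s3\Na A(v,v,v)+O(s^2).
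\]
This is at most $\lambda_n$ for both signs of $s$, so $\Na A(v,v,v)=0$. By the Codazzi equation and polarization, $\Na A$ vanishes on $E\times E\times E$.

Take a local unit tangent field $X$ which satisfies, at $(x,t)$,
\[
X=e_n,\qquad\Na_iX=\delta_{in}\sum_{\lambda_j<\lambda_n}\frac{\Na_nA_{jn}}{\lambda_n-\lambda_j}\,e_j,
\]
and let $f=A(X,X)\le\kappa_+$. Then $\Na_jf=\Na_nA_{jn}$, which is zero if $e_j\in E$. The Weingarten map satisfies $\Box A=|A|^2A$, so
\[
\Box f=|A|^2\lambda_n-2\sum_{\lambda_j<\lambda_n}\frac{(\Na_jf)^2}{\lambda_n-\lambda_j}.
\]
This gives \eqref{eq:claim}.

\medskip
\emph{Step 2. The two-point computation.} Suppose now that $k=k_+(x,y)$ with $y\ne x$. Write
\[
y-x=ru,\qquad u=\cos\theta\,\nu+\sin\theta\,e,\qquad\hat u=\cos\theta\,e-\sin\theta\,\nu,
\]
where $e\in T_xM_t$ is a unit vector and $0\le\theta<\pi/2$. Let $c=\cos\theta$ and $b=\phi'/\phi$. Define $\beta$ by $\tan\beta=b(c)\sin\theta$. Concavity gives $0\le b(c)\le1/c$, so $0\le\beta\le\theta$.

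The ambient gradient of $\log k_+$ in $y$ is $-(u+\tan\beta\,\hat u)/r$, and it is normal to $M_t$ at $y$. Hence the rotation $O$ of the $(\nu,e)$-plane which takes $\nu$ to $\cos(\theta+\beta)\nu+\sin(\theta+\beta)e$ maps $T_xM_t$ onto $T_yM_t$. Put
\[
\gamma=\frac{\theta-\beta}2,\qquad q=\frac2r\sin\frac{\theta+\beta}2,\qquad\text{so that}\qquad Oe-e=-rq(\cos\gamma\,u-\sin\gamma\,\hat u).
\]

Let $f$ be the value of $k_+$ at the pair $(\exp_x\xi,\exp_yO\xi)$, where both points are carried in time by the flow. Regard $r$, $u$ and $c$ as functions of $(\xi,t)$ in the same way. At the base point, the vector $ru$ has derivative $Oe-e$ in the direction $e$, and derivative zero in the tangent directions orthogonal to $e$. It satisfies $\Box(ru)=0$, because $O$ is an isometry. Using also $\Na\nu=-A$ and $\Box\nu=|A|^2\nu$, we find
\begin{align*}
\Na\log r&=-q\cos\gamma\,e,&\Box\log r&=q^2\cos2\gamma,\\
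\Na_eu&=q\sin\gamma\,\hat u,&\Box u&=q^2(\sin^2\gamma\,u-\sin2\gamma\,\hat u).
\end{align*}
Since $c=\langle u,\nu\rangle$, it follows that
\begin{align*}
\Na c&=-\sin\theta\,(q\sin\gamma\,e+Ae),\\
\Box c&=q^2(c\sin^2\gamma+\sin2\gamma\sin\theta)+c|A|^2+2cq\sin\gamma\,A(e,e).
\end{align*}
Finally,
\begin{equation}\label{eq:logf}
\Na\log f=q\cos\gamma\,e+b\Na c,\qquad\Box\log f=-q^2\cos2\gamma+b\,\Box c-b'|\Na c|^2,
\end{equation}
and $\Box f=k(\Box\log f-|\Na\log f|^2)$.

\medskip
\emph{Step 3. The case $c\le1-2a$.} Here $b=1/c$, $\gamma=0$ and $q=k\tan\theta$. So \eqref{eq:logf} gives
\[
\Na f=k\tan\theta\,(k-A)e,\qquad\Box f=k|A|^2-2Z,\qquad Z:=k^2\tan^2\theta\,(k-A(e,e)).
\]
Since $0\le k-\lambda_j\le d_j$, we have $\sum_j(\Na_jf)^2/d_j\le Z$. If $|A|\le\sqrt a\,k/4$, then $Z\ge ak^3/2$, and so $k|A|^2\le Z/4$. Otherwise $k|A|^2\le4a^{-1/2}|A|^3$. In both cases \eqref{eq:claim} holds.

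\medskip
\emph{Step 4. The case $c>1-2a$.} In this step $C$ does not depend on $a$. We have $\gamma^2+\sin^2\theta\le Ca$, $b+|b'|\sin^2\theta\le C$ and $q\le2k$.

Put $\iota=1$ if $c<1-a$, and $\iota=0$ otherwise. If $\iota=0$, then $b=b'=0$. If $\iota=1$, then $q^2\ge ak^2/2$. From \eqref{eq:logf},
\[
\big||\Na\log f|^2-q^2\big|\le Caq^2+C\iota|A|^2,\qquad\Box\log f\le-q^2+Caq^2+C\iota|A|^2.
\]
If $|A|\le ak$, then $d_j\ge k$ and $\iota|A|^2\le2aq^2$. The left side of \eqref{eq:claim} for $f$ is then at most
\[
k\big(\Box\log f+\tfrac34|\Na\log f|^2\big)\le k\big(-\tfrac14+Ca\big)q^2.
\]
We fix $a$ so that this is nonpositive. If $|A|>ak$, we use $d_j\ge k/12$, and the left side is at most $Ck(q^2+|A|^2)\le Ca^{-3}|A|^3$. This proves \eqref{eq:claim}.
\end{proof}

For $\ell>0$ we define
\begin{equation}\label{eq:wQ}
w=\big(1-\sqrt{\fs/\ell}\big)_+,\qquad Q_\ell=\ell^{-1/2}\fs^{3/2}|A|^3\,\mathbf 1_{\{\fs<\ell\}}.
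\end{equation}
By \eqref{eq:basic},
\begin{equation}\label{eq:Qbd}
Q_\ell\le C|A|^2\min\big\{1,\ \ell|A|,\ \sqrt{\fs/\ell}\big\},\qquad Q_\ell\le C\ell^{-1/2}\fs^{-3/2}.
\end{equation}

\begin{lem}\label{lem:energy}
Let $\zeta:\RR^{n+1}\times[t_1,t_2]\to[0,1]$ be Lipschitz with $\zeta(\cdot,t_1)=0$. Then
\[
\sup_t\int w^2\zeta^2\,d\mu_t+\iint(|\Na w|^2+H^2w^2)\zeta^2\le C\iint\Big(w^2(|\bN\zeta|^2+|\partial_t\zeta|)+Q_\ell\,\zeta^2\Big).
\]
\end{lem}

\begin{proof}
By mollification we may assume that $\zeta$ is smooth. The function $w$ is locally semiconvex, so the singular part of its distributional Laplacian is nonnegative. Hence \eqref{eq:evol} gives $\Box w\le CQ_\ell$ in the sense of distributions.

We test this inequality with $2w\zeta^2$ and use $\partial_td\mu_t=-H^2d\mu_t$. For almost every $t$, the derivative $\frac d{dt}\int w^2\zeta^2$ is at most
\[
\int\Big(-2\zeta^2|\Na w|^2+4w\zeta|\Na w||\bN\zeta|+2w^2\zeta\big(|\partial_t\zeta|+H|\bN\zeta|\big)-H^2w^2\zeta^2+CQ_\ell\zeta^2\Big).
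\]
Now apply Young's inequality and integrate in time.
\end{proof}

\section{A criterion for multiplicity one}\label{sec:crit}

In this section, we show that the multiplicity is one whenever $Q_\ell$ is small outside a set of small capacity.

\subsection{Admissible sequences}

\begin{defi}
Let $M^i_t$, $-T_i<t<0$, be closed smooth embedded flows with $T_i\to\infty$ and with area ratios at most $N$. The sequence is admissible if for each compact set $\cK\subset\RR^{n+1}\times(-\infty,0)$ there is a constant $C_\cK$ such that $h_i:=(H-C_\cK)_+$ satisfies $\iint_\cK h_i^2\to0$.
\end{defi}

Along a blow-up sequence, Huisken's formula gives $\iint_\cK|\vec H-x^\perp/2t|^2\to0$. So blow-up sequences are admissible.

For $\xi\in C^1_c(\RR^{n+1})$ we have
\begin{equation}\label{eq:move}
\Big|\frac d{dt}\int\xi\,d\mu_t\Big|\le\int\big(|\bN\xi|H+|\xi|H^2\big)\,d\mu_t.
\end{equation}
Hence an admissible sequence has a subsequence such that $\mu^i_{t_i}\to\mu_t$ whenever $t_i\to t<0$. We may also arrange that $\int h_i^2\,d\mu^i_t\to0$ locally for almost every $t$, and we call such times \emph{good}. At a good time, $\mu_t$ is an integral varifold with locally bounded mean curvature, by Theorem \ref{A:allard}. If $\iint H^2\to0$ on compact sets, the limit is static.

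Let \eqref{eq:blow} converge to $\sqrt{-t}\,\Si_\infty$, and let $x\in\Si_\infty$. A \emph{secondary blow-up sequence} at $x$ is a sequence
\begin{equation}\label{eq:second}
\rho_k^{-1}\big(M^{i_k}_{-1+\rho_k^2t}-x\big),\qquad\rho_k\to0,\quad i_k\to\infty,
\end{equation}
along which $\iint H^2\to0$ on compact sets. For given $\rho_k$, this holds as soon as $i_k$ grows fast enough. If moreover $\rho_k^{-1}(\Si_\infty-x)$ converges to a tangent cone $\mathbf C$, then for rapidly growing $i_k$ the sequence \eqref{eq:second} converges to the static flow $\mathbf C$.

\subsection{The iteration}

For a flow defined at negative times, put
\begin{equation}\label{eq:V}
V(r,\ell)=r^{-n-2}\,\big|P_r\cap\{\fs<\ell\}\big|.
\end{equation}
For $\ee\in(0,1)$, put
\begin{equation}\label{eq:cost}
\cE_\ee(\ell)=\inf_\chi\iint_{P^\ee}\Big(\chi+|\bN\chi|^2+|\partial_t\chi|+(1-\chi)^2Q_\ell\Big),
\end{equation}
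where $\chi$ runs over all Lipschitz functions $\RR^{n+1}\times\RR\to[0,1]$.

\begin{lem}\label{lem:step}
There is $C_1=C_1(n,N)$ such that, for all $\ell$ and $\ee$,
\[
V(1/8,\ell/4)\le C_1\big(V(1,\ell)+\cE_\ee(\ell)\big)^{1+\frac2n}+C_1\cE_\ee(\ell)+C_1\ee.
\]
\end{lem}

\begin{proof}
Fix a cutoff function $\xi$ which equals $1$ on $P_{1/8}$ and vanishes outside $P_{1/2}$ for $t<0$. Given $\chi$, let $J$ be the integral in \eqref{eq:cost}. Apply Lemma \ref{lem:energy} on $[-1,-\ee]$ with $\zeta=\xi(1-\chi)$. Since $w^2\le\mathbf 1_{\{\fs<\ell\}}$, the right side is at most $C(V(1,\ell)+J)$. The Sobolev inequality \eqref{eq:sob} for $w\zeta$ then gives
\[
\iint_{P^\ee}(w\zeta)^{2+\frac4n}\le C\big(V(1,\ell)+J\big)^{1+\frac2n}.
\]
On $P_{1/8}\cap\{\fs<\ell/4\}$ we have $w\zeta\ge1/4$, except where $\chi>1/2$ or $t>-\ee$. These exceptional points have measure at most $2J+N\ee$.
\end{proof}

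\begin{defi}
An admissible sequence is tame if $\cE^i_\ee(\ell_i)\to0$ for every $\ee\in(0,1)$ and every sequence $\ell_i\to0$. Here $\cE^i_\ee$ is computed for $M^i_t$.
\end{defi}

\begin{prop}\label{prop:crit}
Assume that all blow-up sequences at $(x_0,T)$ are tame.
\begin{enumerate}
\item[(1)] Every tangent flow $\sqrt{-t}\,\Si_\infty$ at $(x_0,T)$ has multiplicity one.
\item[(2)] If all secondary blow-up sequences at $x\in\Si_\infty$ are also tame, then every tangent cone of $\Si_\infty$ at $x$ has multiplicity one.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), let $\bar V$ be the function $V$ of the flow $M_{T+t}-x_0$. For (2), let $\bar V$ be the upper limit, as $i\to\infty$, of the functions $V$ of the flows $M^i_{t-1}-x$.

\medskip
\emph{Step 1.} We show that in both cases
\begin{equation}\label{eq:tight}
\lim_{\sigma\to0}\ \limsup_{r\to0}\ \bar V(r,\sigma r)=0.
\end{equation}
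First note that
\begin{equation}\label{eq:start}
\lim_{\ell\to0}\bar V(r,\ell)=0\quad\text{for each small }r.
\end{equation}
In case (1) this holds because $\fs>0$. In case (2) it follows from \eqref{eq:tight} for case (1), which we prove first.

Let $\vartheta>0$ be so small that $C_1(2\vartheta)^{1+2/n}\le\vartheta/2$. We claim that there are $r_0,\sigma_0>0$ such that, for $r\le r_0$ and $\ell\le\sigma_0r$,
\[
\bar V(r,\ell)\le\vartheta\quad\Longrightarrow\quad\bar V(r/8,\ell/4)\le\vartheta.
\]
If not, rescaling the counterexamples gives a blow-up sequence, or a secondary one, and numbers $\ell_k\to0$, with $V(1,\ell_k)\le2\vartheta$ and $V(1/8,\ell_k/4)>\vartheta$. The sequence is tame, so this contradicts Lemma \ref{lem:step} with $C_1\ee\le\vartheta/4$.

By \eqref{eq:start}, choose $\sigma\le\sigma_0$ with $\bar V(r_0,\sigma r_0)\le\vartheta$. Since $\bar V$ is nondecreasing in $\ell$, induction gives $\bar V(r,\sigma r)\le\vartheta$ for all $r=8^{-k}r_0$. Hence $\bar V(r,\sigma r)\le8^{n+2}\vartheta$ for all $r\le r_0$. As $\vartheta$ is arbitrary, \eqref{eq:tight} follows.

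\medskip
\emph{Step 2.} By \eqref{eq:tight}, the tangent flow, or the static tangent cone, is the limit $\mu_t$ of a sequence of flows with
\[
\lim_{\sigma\to0}\ \limsup_i\,\big|P_1\cap\{\fs<\sigma\}\big|=0.
\]
Let $\Theta$ be the multiplicity of $\mu_t$. Along a subsequence, the restrictions of $d\mu^i_t\,dt$ to $\{\fs\ge\sigma\}$ converge to $f_\sigma\,d\mu_t\,dt$, where $0\le f_\sigma\le1$.

By Lemma \ref{lem:dens}, for almost every $t$ we have $\int_{B_r(z)}f_\sigma\,d\mu_t\le(1+Cr/\sigma)\omega_nr^n$ for all $z$ and all small $r$. Differentiating gives $f_\sigma\Theta\le1$ almost everywhere. Therefore
\[
\iint_{P_1}(1-1/\Theta)\le\iint_{P_1}(1-f_\sigma)\longrightarrow0\qquad\text{as }\sigma\to0.
\]
So $\Theta=1$ almost everywhere in $P_1$. By self-similarity the same holds on the whole limit.
\end{proof}

\section{Estimates near the necks}\label{sec:neck}

In this section, we show that $Q_\ell$ is negligible except at points where the flow is smooth, curved and almost static at scale $\ell$. Let $\gamma_0$ be the constant of Lemma \ref{lem:level}.

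\begin{lem}\label{lem:dich}
There is $\eta=\eta(n,N)\in(0,1)$ with the following property. Let $M_t$, $|t|\le1/\eta$, be a closed smooth embedded flow with area ratios at most $N$. Assume that $0\in M_0$, that $\fs(0,0)\ge1/\eta$, and that
\[
\int_{B_{1/\eta}}H^2\,d\mu_0+\iint_{B_{1/\eta}\times[-1/\eta,1/\eta]}H^2\le\eta.
\]
Then one of the following holds:
\begin{enumerate}
\item[(a)] $\mu_0\big(B_1\cap\{\fs>1/(4\eta)\}\big)\le\gamma_0$;
\item[(b)] $M_0\cap B_1$ is a single graph of slope at most $1/10$, on which $|A|+|\Na A|+|\Na^2A|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that both fail for a sequence of flows with $\eta_i\to0$. We may assume $\nu(0)=e_{n+1}$. By \eqref{eq:basic} and Theorem \ref{A:allard}, a subsequence of the slices $M^i_0$ converges to the hyperplane $\RR^n$ with some multiplicity $m\ge0$. By \eqref{eq:move}, all other slices have the same limit. If $m=0$, then (a) holds for large $i$. If $m=1$, then (b) holds for large $i$, by Theorem \ref{A:white}.

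Let $m\ge2$. Apply Lemma \ref{lem:count} with a function $\xi$ which equals $1$ on $B_2$ and is supported in $B_3$. Then $u_i\to m$ in measure on the unit disk of $\RR^n$.

Suppose that $x\in M^i_0\cap B_1$ has $\fs>1/(4\eta_i)$ and $|\langle\nu,e_{n+1}\rangle|\ge1/2$. By \eqref{eq:basic}, for large $i$ the point $x$ is the only point of $M^i_0\cap B_3$ on its vertical line. So $u_i=1$ at the projection of $x$. The area of the set of such $x$ is therefore at most twice the measure of $\{u_i=1\}$ in the unit disk, which tends to zero. The area of $B_1\cap\{|\langle\nu,e_{n+1}\rangle|<1/2\}$ also tends to zero. Thus (a) holds for large $i$, a contradiction.
\end{proof}

\begin{prop}\label{prop:neck}
Let $M^i_t$ be admissible, and let $\cK\subset\RR^{n+1}\times(-\infty,0)$ be compact. Assume that $\iint_{\cK'}|A|^2$ is bounded for some compact neighborhood $\cK'$ of $\cK$. Let $\ell_i\to0$ and $\ee'>0$. Then there are constants $\delta,r_*,c_*>0$ and sets $\cN_i\subset\cK$ of points of the flows, with the following properties.
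\begin{enumerate}
\item[(1)] $\limsup_i\iint_{\cK\setminus\cN_i}Q_{\ell_i}\le\ee'$.
\item[(2)] If $(x_i,t_i)\in\cN_i$ along a subsequence, then the flows $\ell_i^{-1}(M^i_{t_i+\ell_i^2t}-x_i)$ subconverge to a static stationary varifold $W$. The convergence is locally smooth with multiplicity one in $B_{r_*}\times\RR$. Moreover, $0\in W$, and $|A|\ge\delta/2$ on $W\cap B_{r_*}$.
\item[(3)] For each $L$ and all large $i$,
\[
\int_{B_{\ell_i}(x)}|A|^2\,d\mu^i_s\ge c_*\ell_i^{n-2}\qquad\text{whenever }(x,t)\in\cN_i\text{ and }|s-t|\le L\ell_i^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $\ell=\ell_i$, and let $h_i$ be taken with respect to $\cK'$. We discard three sets of points in turn.

\medskip
\emph{Step 1.} Let $F_i=\cK\cap\{\delta\ell\le\fs<\ell,\ |A|\ge\delta/\ell\}$. By \eqref{eq:Qbd}, $Q_\ell\le C\sqrt\delta\,|A|^2$ on $\cK\setminus F_i$. Fix $\delta\in(0,1)$ so that this set contributes at most $\ee'/2$ to the integral of $Q_\ell$. On $F_i$ we have
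\begin{equation}\label{eq:onF}
Q_\ell\le C\delta^{-3/2}\ell^{-2}.
\end{equation}

\emph{Step 2.} Choose $L_i\to\infty$ so slowly that $L_i^{n+3}\big(\ell^2+\iint_{\cK'}h_i^2\big)\to0$. Call a point $(x,t)\in\cK$ of the flow \emph{quiet} if
\begin{equation}\label{eq:quiet}
\ell^{2-n}\int_{B_{L_i\ell}(x)}h_i^2\,d\mu_t^i+\ell^{-n}\iint_{B_{L_i\ell}(x)\times[t-L_i\ell^2,\,t+L_i\ell^2]}h_i^2\le\frac1{L_i}.
\end{equation}
By Fubini's theorem and the area bound, the points which are not quiet have measure at most $CL_i^{n+2}\ell^2\iint_{\cK'}h_i^2=o(\ell^2)$. By \eqref{eq:onF}, those in $F_i$ contribute $o(1)$. At quiet points, the left side of \eqref{eq:quiet} with $H$ in place of $h_i$ tends to zero uniformly.

\medskip
\emph{Step 3.} Fix $\sigma\le\eta\delta$. For large $i$, Lemma \ref{lem:dich} applies at scale $\rho=\sigma\ell$ at each quiet point $(x,t)$ of $F_i$. Put
\[
\psi=\min\Big\{1,\big(2\sqrt{\fs/(\delta\ell)}-1\big)_+\Big\}.
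\]
Then $\psi=1$ on $F_i$, $\{\psi>0\}=\{\fs>\delta\ell/4\}$, and $|\Na\psi|\le2\delta^{-1/2}|\Na w|$. If (a) holds at $(x,t)$, Lemma \ref{lem:level} gives
\[
\mu^i_t\big(B_{\rho/2}(x)\cap\{\psi=1\}\big)\le C\delta^{-1}\rho^2\int_{B_\rho(x)}(|\Na w|^2+H^2)\,d\mu^i_t.
\]
Sum this over a maximal $\rho/2$-separated set of such points, and integrate in $t$. By Lemma \ref{lem:energy} and $Q_\ell\le C|A|^2$, the integral $\iint(|\Na w|^2+H^2)$ is bounded on a neighborhood of $\cK$. So the points where (a) holds have measure at most $C\delta^{-1}\sigma^2\ell^2$, with $C$ independent of $\sigma$. By \eqref{eq:onF} they contribute at most $C\delta^{-5/2}\sigma^2$. We fix $\sigma$ so that this is less than $\ee'/2$.

\medskip
\emph{Step 4.} Let $\cN_i$ be the set of quiet points of $F_i$ at which (a) fails. Then (1) holds. At the points of $\cN_i$ we have (b).

Consider the rescaled flows in (2). By Step 2 and \eqref{eq:move}, they subconverge to a static stationary varifold $W$. By (b), $W$ is a smooth graph of multiplicity one in $B_\sigma$, with $|\Na A|\le\sigma^{-2}$ and $|A|(0)\ge\delta$. Theorem \ref{A:white} gives smooth convergence there at all times. This proves (2) with $r_*=\delta\sigma^2/4$.

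Finally, (3) follows from (2) by contradiction, with $c_*=\delta^2\omega_nr_*^n/8$.
\end{proof}

\section{Two classes of tame sequences}\label{sec:tame}

To prove that a sequence is tame, it is enough to fix $\ee$, $\ell_i\to0$ and $\ee'>0$, and to show that every subsequence has a further one with $\limsup\cE^i_\ee(\ell_i)\le C\ee'$. We therefore pass to subsequences freely.

\subsection{Flows with symmetry}

Let $G$ be as in (A). For $n_j\ge2$ put $\pi_j(x)=|x^{(j)}|$, and for $n_j=1$ put $\pi_j(x)=x^{(j)}$. Then $\pi=(\pi_1,\pi_2,\pi_3)$ takes values in $\RR^3$, and $|\pi(x)-\pi(y)|$ is the distance between the orbits of $x$ and $y$. Let $\varrho=\min\{\pi_j:n_j\ge2\}$ be the distance to the axes, with $\varrho=\infty$ if $n=2$. Where $\varrho>0$, the orbits are products of round spheres and have dimension $n-2$.

Identify $\RR^3$ with the product of one coordinate line from each factor, and let $M$ be a closed $G$-invariant hypersurface. Then $M$ is also invariant under $O(n_j)$ for $n_j\ge2$. So its normal is tangent to $\RR^3$ along the \emph{section} $S=M\cap\RR^3$, and $S$ is a smooth closed surface. A flow starting from $M$ stays $G$-invariant. Its sections move by an isotopy, so their total genus $g$ is constant.

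The principal curvatures of $M$ are those of $S$, together with $n-2$ numbers bounded by $1/\varrho$. For an invariant function $f\ge0$ and $r\le\varrho(x)/10$, integration over the orbits gives
\begin{equation}\label{eq:fib}
C^{-1}\int_{M\cap B_r(x)}f\le r^{n-2}\int_{S\cap B_r(\pi(x))}f\le C\int_{M\cap B_{2r}(x)}f.
\end{equation}
In particular, the area ratios of $S$ are bounded by $CN$ at these scales. So Theorem \ref{A:GB} and \eqref{eq:fib} give
\begin{equation}\label{eq:GB}
\int_{M\cap B_r(x)}|A|^2\le C(N,g)\,r^{n-2}+C\int_{M\cap B_{4r}(x)}H^2\qquad\text{for }r\le\varrho(x)/20.
\end{equation}

\begin{prop}\label{prop:sym}
Let $M^i_t$ be admissible. Assume that there are vectors $p_i$ such that the flows $M^i_t+p_i$ are $G$-invariant, with sections of genus at most $g$. Then the sequence is tame.
\end{prop}

\begin{proof}
On $M^i_t$ we write $\pi$ and $\varrho$ for $\pi(\cdot+p_i)$ and $\varrho(\cdot+p_i)$. We may assume that each component $p_i^{(j)}$ either converges or tends to infinity.

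\medskip
\emph{Step 1. A cutoff near the axes.} Fix $j$ with $n_j\ge2$, and let $y=x^{(j)}+p_i^{(j)}$. The tangent space of the flow contains that of the orbit, so $\dv_My=n_j-1+|\Na\pi_j|^2$. For $s\in(0,1)$ it follows that
\[
\dv_M\frac{y}{\max\{\pi_j,s\}^2}\ge s^{-2}\,\mathbf 1_{\{\pi_j<s\}}.
\]
Put $\Phi_\cK(s)=\limsup_i|\cK\cap\{\pi_j<s\}|$. Multiply the vector field by a cutoff function, and use the first variation formula and admissibility. For any compact neighborhood $\cK'$ of $\cK$ we get
\[
\Phi_\cK(s)\le Cs^2\limsup_i\iint_{\cK'}\frac1{\max\{\pi_j,s\}}\le Cs^2\Big(1+\sum_{s\le2^{-m}\le1}2^m\Phi_{\cK'}(2^{-m})\Big).
\]
We start from $\Phi\le C$ and apply this three times on nested compact sets. This gives in turn $\Phi\le Cs$, then $\Phi\le Cs^2\log(2/s)$, and finally $\Phi\le Cs^2$.

Let $\chi^0=\min\{1,\log_+(s/\varrho)/\log(1/s)\}$, which equals $1$ where $\varrho\le s^2$. By the last bound,
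\[
\limsup_i\iint_{P^\ee}(\chi^0+|\bN\chi^0|^2)\le Cs^2+\frac{C}{\log(1/s)}.
\]
Fix $s$ so that the right side is at most $\ee'$.

\medskip
\emph{Step 2. Counting the necks.} There are a compact set $\cK$ and a compact neighborhood $\cK'$ of it such that, for large $i$,
\[
P^\ee\cap\{\varrho\ge s^2\}\subset\cK\subset\cK'\subset\{\varrho\ge s^2/4\}.
\]
By \eqref{eq:GB}, $\iint_{\cK'}|A|^2$ is bounded. So Proposition \ref{prop:neck} provides sets $\cN_i$.

Write $\ell=\ell_i$, fix $L$, and divide time into intervals $I_m$ of length $L\ell^2$. Consider the points $\pi(x)$ such that $(x,t)\in\cN_i$ for some $t\in I_m$. Choose a maximal $2\ell$-separated subset $z_{m,1},\dots,z_{m,J_m}$ of them.

By Proposition \ref{prop:neck}(3) and \eqref{eq:fib}, at \emph{every} time in $I_m$ the integral of $|A|^2$ over the part of the section in $B_\ell(z_{m,\alpha})$ is at least $c_*/C$. For fixed $m$ these balls are disjoint. Now cover $\cK$ by finitely many cylinders of a small fixed radius, and apply \eqref{eq:fib} at that radius. For large $i$ we obtain
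\begin{equation}\label{eq:count}
\sum_mJ_m\,L\ell^2\le C\iint_{\cK'}|A|^2\le C_2,
\end{equation}
where $C_2$ does not depend on $L$ or $i$.

\medskip
\emph{Step 3. A cutoff near the necks.} Let $R>4$. With $d=|\pi-z_{m,\alpha}|$, put
\[
\chi_{m,\alpha}(x,t)=\Big(1-\frac{\dist(t,I_m)}{L\ell^2}\Big)_+\min\Big\{1,\frac{\log_+(R\ell/d)}{\log(R/2)}\Big\},\qquad\chi^1=\max_{m,\alpha}\chi_{m,\alpha}.
\]
Then $\chi^1=1$ on $\cN_i$. The set $\{d\le r\}$ is the $r$-neighborhood of an orbit. For $r\le R\ell$ and large $i$, its part in $\bar B_1$ is covered by $Cr^{2-n}$ balls of radius $r$. So this part has area at most $Cr^2$ in each time slice. Together with \eqref{eq:count}, this gives
\[
\iint_{P^\ee}\big(\chi^1+|\bN\chi^1|^2+|\partial_t\chi^1|\big)\le CC_2\Big(R^2\ell^2+\frac1{\log R}+\frac{R^2}L\Big).
\]
Choose first $R$ and then $L$ so that the right side is at most $\ee'$ for large $i$.

Finally, let $\chi=\max\{\chi^0,\chi^1\}$. In $P^\ee$, the function $1-\chi$ vanishes outside $\cK\setminus\cN_i$. So Proposition \ref{prop:neck}(1) gives $\limsup\cE^i_\ee(\ell_i)\le3\ee'$.
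\end{proof}

\subsection{Flows with bounded index}

We call an open set $U\subset\RR^{n+1}$ \emph{$\Lambda$-stable} for a hypersurface $M$ if
\[
\int|A|^2f^2\le\int(|\Na f|^2+\Lambda f^2)\qquad\text{for all }f\in C_c^1(M\cap U).
\]
An admissible sequence has \emph{bounded index} if the following holds. For each cylinder $B_R\times[t_1,t_2]$ with $t_2<0$, there are $I$ and $\Lambda$ such that, for large $i$ and all $t\in[t_1,t_2]$, any family of disjoint open subsets of $B_R$ which are not $\Lambda$-stable for $M^i_t$ has at most $I$ members.

Test functions with disjoint supports are orthogonal. So under (C), all blow-up sequences and all secondary ones have bounded index.

\begin{lem}\label{lem:stable}
Let $M_i$ be closed embedded hypersurfaces with area ratios at most $N$, converging to $W$ in an open set $U$. Assume that $\int H^2\to0$ locally in $U$, and that $U$ is $\Lambda_i$-stable for $M_i$ with $\Lambda_i\to0$. Then $W$ satisfies the hypotheses of Theorem \ref{A:wick} in $U$.
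\end{lem}

\begin{proof}
The varifold $W$ is stationary and integral. Stability gives $\int_{B_r(x)}|A|^2\le Cr^{n-2}$ for small $r$. So Lemma \ref{lem:book} shows that no tangent cone of $W$ is a book.

Let $f$ have compact support in a component of $\reg W$. Extend $f$ to an ambient function which vanishes on the rest of the support of $W$. The right side of the stability inequality converges by varifold convergence, and the left side is lower semicontinuous by Theorem \ref{A:hut}. The multiplicity is constant on the component, so $\reg W$ is stable.
\end{proof}

\begin{lem}\label{lem:Y}
Let $\mu_t$ be the limit of an admissible sequence with bounded index, and let $t$ be a good time. Let $Y_t$ be the set of points in the support of $\mu_t$ at which no tangent cone is a multiple of a hyperplane. Then $\dim Y_t\le n-7$, and $Y_t=\emptyset$ if $n\le6$.
\end{lem}

\begin{proof}
Let $\mathbf C$ be a tangent cone of $\mu_t$. It is the limit of rescaled slices $M^i_t$ along which $\int H^2\to0$ locally and the constant $\Lambda$ is scaled to zero.

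Fix $L>1$. Along a subsequence, one of the $I+1$ annuli $\{L^{2j}<|x|<L^{2j+2}\}$, $0\le j\le I$, is stable for these slices. By Lemma \ref{lem:stable} and dilation invariance, $\mathbf C$ satisfies the hypotheses of Theorem \ref{A:wick} in $\{1/L<|x|<L\}$. Since $L$ is arbitrary, it does so in $\RR^{n+1}\setminus\{0\}$.

The hypotheses then hold in all of $\RR^{n+1}$. Indeed, $\mathbf C$ is not a book, as one sees at a nonzero point of the axis. Also, $0\in\reg\mathbf C$ only if $\mathbf C$ is flat. Hence $\dim\sing\mathbf C\le n-7$.

Consequently $\mathbf C$ is a multiple of a hyperplane if $n\le6$, or if $\mathbf C$ is invariant under the translations of an $(n-6)$-dimensional subspace. The lemma now follows from the stratification in Theorem \ref{A:allard}.
\end{proof}

\begin{prop}\label{prop:index}
If $n\ge3$, every admissible sequence with bounded index is tame.
\end{prop}

\begin{proof}
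Take $I$, $\Lambda$ and $h_i$ for the cylinder $B_{100}\times[-2,-\ee/2]$. Below, ``stable'' means $\Lambda$-stable.

\medskip
\emph{Step 1. A Morrey bound.} We claim that, for $t\in[-2,-\ee/2]$,
\begin{equation}\label{eq:morrey}
\int_{B_r(x)}|A|^2\,d\mu^i_t\le Cr^{n-2}\qquad\text{for }x\in\bar B_2,\ r\le5.
\end{equation}
For $y\in M^i_t\cap B_r(x)$, let $s(y)$ be the largest $s\in\{r,r/2,r/4,\dots\}$ such that $B_{2s}(y)$ is stable. Then $\int_{B_{s(y)}(y)}|A|^2\le Cs(y)^{n-2}$.

If $s(y)=s<r$, then $B_{4s}(y)$ is not stable. So all such $y$ lie in $I$ balls of radius $8s$. Hence, for each $s$, the set $\{s(y)=s\}$ is covered by $C(1+I)$ balls of radius $s$ centered in that set. The sum of $s^{n-2}$ over $s$ converges because $n\ge3$. This proves \eqref{eq:morrey}.

\medskip
\emph{Step 2. Removing two sets.} Apply Proposition \ref{prop:neck} with $\cK=P^\ee$. Since $Q_\ell\le C|A|^2$ and we may take $\chi=0$, it suffices to show that $\iint_{\cN_i}|A|^2\to0$.

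Fix $r_0\in(0,1)$, and put $\eta_i=(\iint h_i^2)^{1/2}+1/i$. Let $\cN_i'$ be the set of points $(x,t)\in\cN_i$ such that $B_{r_0}(x)$ is stable and
\begin{equation}\label{eq:smallh}
\int_{B_r(x)}h_i^2\,d\mu^i_t\le\eta_ir^{n-2}\qquad\text{for all }r\le r_0.
\end{equation}
At each time, the points which fail the first condition lie in $I$ balls of radius $2r_0$. Those which fail the second lie, by the Vitali covering lemma, in balls of radii $5r_\alpha$ with $\sum r_\alpha^{n-2}\le\eta_i^{-1}\int h_i^2\,d\mu_t^i$. By \eqref{eq:morrey},
\[
\limsup_i\iint_{\cN_i\setminus\cN_i'}|A|^2\le Cr_0^{n-2}.
\]

Let $\omega$ be a weak limit of the measures $|A|^2\mathbf 1_{\cN_i'}\,d\mu^i_t\,dt$. By \eqref{eq:morrey}, $\omega=\omega_t\,dt$ with $\omega_t(B_r(x))\le Cr^{n-2}$. In Step 3 we show that $x\in Y_t$ whenever $t$ is good and $(x,t)$ lies in the support of $\omega$. Since $\mathcal H^{n-2}(Y_t)=0$ by Lemma \ref{lem:Y}, this gives $\omega=0$. Letting $r_0\to0$ then finishes the proof.

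\medskip
\emph{Step 3. Flatness propagates to small scales.} Suppose that $(x_i,t_i)\in\cN_i'$ converges to $(x,t)$, where $t$ is good and $x\notin Y_t$. By the definition of $\cN_i'$, Lemma \ref{lem:stable} applies on every ball to $\rho_i^{-1}(M^i_{t_i}-x_i)$, for any sequence $\rho_i\to0$.

Since $x\notin Y_t$, we can choose $\rho_i=2^{a_i}\ell_i\to0$, with integers $a_i\to\infty$, so that the limit is a hyperplane with some multiplicity $m\ge0$. Define the tilt
\[
E_i(r)=\min_{|e|=1}\ r^{-n}\int_{B_r(x_i)}\big(1-\langle\nu,e\rangle^2\big)\,d\mu^i_{t_i},
\]
and put $\ee_2=4^{-n}\ee_1/10$, where $\ee_1$ is given by Theorem \ref{A:wick}. Let $b_i\ge0$ be the least integer such that $E_i(2^b\ell_i)\le\ee_2$ for all integers $b\in[b_i,a_i]$. Since $E_i(2^{-k}\rho_i)\to0$ for each $k$, we have $a_i-b_i\to\infty$.

Let $W$ be a limit of $(2^{b_i}\ell_i)^{-1}(M^i_{t_i}-x_i)$. Its tilt in $B_{2^k}$ is at most $\ee_2$ for every $k\ge0$. The same is then true for the tilt in $B_4$ of a cone $\mathbf C=\lim2^{-k}W$, taken along a subsequence. On a stationary cone $\langle y,\nu\rangle=0$, so
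\[
\langle y,e\rangle^2\le|y|^2\big(1-\langle\nu,e\rangle^2\big).
\]
Hence $\int_{B_3}\langle y,e\rangle^2\,d\mathbf C<\ee_1$ for some unit vector $e$. So Theorem \ref{A:wick}(2) applies to $2^{-k}W$ for infinitely many $k$. It follows that the support of $W$ is smooth with $A=0$. Thus it is empty or a union of parallel hyperplanes.

If $b_i>0$ along a subsequence, this contradicts $E_i(2^{b_i-1}\ell_i)>\ee_2$. If $b_i=0$ along a subsequence, it contradicts Proposition \ref{prop:neck}(2).
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We treat the multiplicity first, and then the singular set in each case.

\medskip
\emph{Step 1. Multiplicity one.} Under (A), all blow-up sequences and all secondary ones are tame by Proposition \ref{prop:sym}. Under (C) with $n\ge3$, the same holds by Proposition \ref{prop:index}. If $n=2$, then (A) holds and part (3) follows from part (1).

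Under (B), consider a blow-up sequence on a compact set. There $|A|\le f_i+\Lambda h_i$, where $f_i$ is bounded in $L^p$ and $h_i\to0$ in $L^2$. So $|A|^2$ is uniformly integrable. Since $Q_{\ell_i}\le C|A|^2\min\{1,\ell_i|A|\}$, we get $\iint_{P^\ee}Q_{\ell_i}\to0$. Thus the sequence is tame, with $\chi=0$.

In all cases $\Si_\infty$ has multiplicity one, by Proposition \ref{prop:crit}(1). By Theorem \ref{A:allard}, $\reg\Si_\infty$ has full measure. By Theorem \ref{A:white}, the convergence is smooth away from the singular set.

\medskip
\emph{Step 2. The singular set under (A).} Let $x\in\Si_\infty$ lie outside the axes listed in part (1), and let $\mathbf C$ be a tangent cone at $x$. By Proposition \ref{prop:crit}(2), $\mathbf C$ has multiplicity one.

The cone $\mathbf C$ is the limit of slices, at a good time, of a secondary blow-up sequence whose axes go to infinity. The orbits converge to parallel $(n-2)$-planes, so $\mathbf C=\mathbf C'\times\RR^{n-2}$. By \eqref{eq:GB} and Lemma \ref{lem:book}, no tangent cone of $\mathbf C$ is a book. So the link of $\mathbf C'$ is a geodesic network in $S^2$ without vertices, that is, a great circle. Hence $\Si_\infty$ has density one at $x$, and $x$ is regular.

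\medskip
\emph{Step 3. The singular set under (B).} By Fatou's lemma on the regular part, and since $H\le|x|/2$ on $\Si_\infty$, we have $|A|\in L^p_{\rm loc}(\Si_\infty)$. The regular part has full measure and $|A|^2$ is uniformly integrable. So the measures $|A|^2d\mu^i_t\,dt$ converge to the corresponding measure of the tangent flow.

Let $x\in\Si_\infty$ satisfy
\begin{equation}\label{eq:decay}
\lim_{r\to0}\ r^{p-n}\int_{\Si_\infty\cap B_r(x)}|A|^p=0.
\end{equation}
Consider the flows $M^i_{t-1}-x$, and let $\bar V$ be as in the proof of Proposition \ref{prop:crit}(2). Note that \eqref{eq:start} holds, because it uses only the tameness of blow-up sequences. By H\"older's inequality,
\[
\mathfrak e(r):=\limsup_i\ r^{-n}\iint_{\bar P_r}|A|^2\longrightarrow0\qquad\text{as }r\to0.
\]
Lemma \ref{lem:step}, with $\chi=0$ and $\ee\to0$, gives for all $\ell>0$
\[
\bar V(r/8,\ell/4)\le C\big(\bar V(r,\ell)+\mathfrak e(r)\big)^{1+\frac2n}+C\mathfrak e(r).
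\]
Choose $r_0$ small, and then choose $\ell_0$ by \eqref{eq:start} so that $\bar V(r_0,\ell_0)$ is small. Put $r_k=8^{-k}r_0$ and $\ell_k=4^{-k}\ell_0$. By induction,
\[
\bar V(r_{k+1},\ell_{k+1})\le\tfrac12\bar V(r_k,\ell_k)+C\mathfrak e(r_k),
\]
so $\bar V(r_k,\ell_k)\to0$. By Lemma \ref{lem:dens}, the limit flow satisfies
\[
r_k^{-n-2}|P_{r_k}|\le(1+Cr_k/\ell_k)\,\omega_n+\bar V(r_k,\ell_k)\longrightarrow\omega_n.
\]
The left side tends to $\omega_n$ times the density of $\Si_\infty$ at $x$. So this density is one, and $x$ is regular.

If $p\ge n$, then \eqref{eq:decay} holds at every point. Let $p<n$, and let $Y$ be a bounded set on which the upper limit in \eqref{eq:decay} exceeds some $\vartheta>0$. The Vitali covering lemma gives $\mathcal H^{n-p}(Y)\le C\vartheta^{-1}\int_{\Si_\infty\cap U}|A|^p$ for every open $U\supset Y$. In particular $\mathcal H^n(Y)=0$. So we can choose $U$ to make the right side arbitrarily small, and $\mathcal H^{n-p}(Y)=0$.

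\medskip
\emph{Step 4. The singular set under (C).} By Lemma \ref{lem:Y} and self-similarity, $\Si_\infty$ has a flat tangent cone at every point outside a set of dimension at most $n-7$, and this set is empty if $n\le6$. Such a cone has multiplicity one by Proposition \ref{prop:crit}(2). So the point is regular. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Sufficiency is contained in Theorem \ref{theo:main}. Conversely, suppose that all tangent flows are smooth with multiplicity one. By Theorem \ref{A:white}, every blow-up sequence subconverges smoothly. So for each $R$, $|A|$ is bounded on $\Si_\tau\cap B_R$ as $\tau\to\infty$. This implies (B) for every $p$, and it implies (C).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H}]
By Theorem \ref{theo:main}, any tangent flow $\sqrt{-t}\,\Si_\infty$ is smooth with multiplicity one. It is nonempty, since the flow reaches $x_0$. If the upper limit were zero, then $x^\perp=-2\vec H=0$ on $\Si_\infty$. So $\Si_\infty$ would be a smooth cone, hence a hyperplane. By Theorem \ref{A:white}, $(x_0,T)$ would be a regular point, a contradiction.
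\end{proof}

\appendix

\section{Results quoted from the literature}\label{app:A}

The Michael--Simon inequality \cite{MS} states that $\|f\|_{n/(n-1)}\le C(n)\int(|\Na f|+Hf)$ for Lipschitz $f\ge0$ on a closed hypersurface. Applying it to a power of $f$ and using H\"older's inequality, one obtains for $n\ge2$
\begin{equation}\label{eq:sob}
\int f^{2+\frac4n}\le C(n)\Big(\int|\Na f|^2+H^2f^2\Big)\Big(\int f^2\Big)^{\frac2n}.
\end{equation}

\begin{theo}[\cite{Al72,AA,Wh97}]\label{A:allard}
\begin{enumerate}
\item[(1)] A sequence of integral varifolds with locally bounded mass and first variation subconverges to an integral varifold. An integral varifold is determined by its area measure.
\item[(2)] A stationary integral $n$-varifold has constant multiplicity on each component of its regular part. If it is supported in a hyperplane, it is an integer multiple of that hyperplane.
\item[(3)] If an integral varifold satisfies $\vec H=-x^\perp/2$, then every point of density one is regular.
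\item[(4)] For an integral varifold with locally bounded mean curvature, the points of the support at which no tangent cone is invariant under the translations of a $(d+1)$-dimensional subspace form a set of Hausdorff dimension at most $d$.
\item[(5)] A stationary integral $1$-varifold in $S^2$ is a finite geodesic network.
\end{enumerate}
\end{theo}

\begin{theo}[White \cite{Wh05}]\label{A:white}
Let closed smooth flows with bounded area ratios converge weakly at each time. Suppose that in an open subset of space-time the limit is a smooth properly embedded flow of multiplicity one. Then the convergence is locally smooth in that subset. If a tangent flow at $(x_0,T)$ is a hyperplane of multiplicity one, then $|A|$ is bounded near $(x_0,T)$.
\end{theo}

\begin{theo}[Ilmanen \cite{Il}; see also \cite{LW2}]\label{A:GB}
Let $S\subset\RR^3$ be a closed smooth embedded surface of total genus $g$. Then
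\[
\int_{S\cap B_r(z)}|A|^2\le2\int_{S\cap B_{2r}(z)}H^2+C\Big(g+\sup_{r\le s\le2r}s^{-2}\operatorname{Area}(S\cap B_s(z))\Big).
\]
\end{theo}

\begin{theo}[Hutchinson \cite{Hut}]\label{A:hut}
Let smooth properly embedded hypersurfaces $M_i\subset U$ converge as varifolds to a constant multiple $W$ of a smooth hypersurface. Then $\int|A|^2f^2\,dW\le\liminf\int_{M_i}|A|^2f^2$ for all $f\in C_c(U)$.
\end{theo}

A \emph{book} is a stationary cone supported on three or more distinct half-hyperplanes, its \emph{pages}, which meet along a common $(n-1)$-dimensional subspace.

\begin{theo}[Wickramasekera \cite{Wi}]\label{A:wick}
Let $W$ be a stationary integral $n$-varifold in an open set $U\subset\RR^{n+1}$. Assume that $\int|A|^2f^2\le\int|\Na f|^2$ for all $f\in C^1_c(\reg W)$, and that no tangent cone of $W$ is a book.
\begin{enumerate}
\item[(1)] $\dim\sing W\le n-7$, and $\sing W=\emptyset$ if $n\le6$.
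\item[(2)] There is $\ee_1=\ee_1(n,N)>0$ with the following property. If $B_2\subset U$, the area ratios of $W$ are at most $N$, and $\int_{B_2}\langle y,e\rangle^2\,dW\le\ee_1$ for some unit vector $e$, then the support of $W$ is smooth in $B_{1/4}$, with $|A|\le1$ there.
\end{enumerate}
\end{theo}

These are the regularity and sheeting theorems of \cite{Wi}. By Hopf's boundary point lemma, the absence of books implies the structural hypothesis of that paper; see also \cite[Section 3]{TW}.

\section{Three lemmas on hypersurfaces}\label{app:B}

Throughout this appendix, hypersurfaces are closed, smooth and embedded.

\begin{lem}\label{lem:level}
There is $\gamma_0=\gamma_0(n)>0$ with the following property. If $\psi$ is Lipschitz on $M$ and $\mu(B_\rho\cap\{\psi>0\})\le\gamma_0\rho^n$, then
\[
\mu(B_{\rho/2}\cap\{\psi\ge1\})\le\rho^2\int_{B_\rho}(|\Na\psi|^2+H^2).
\]
\end{lem}

\begin{proof}
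Scale so that $\rho=1$, and denote the right side by $D$. Let $U_k=B_{(1+2^{-k})/2}\cap\{\psi>1-2^{-k}\}$ and $v_k=\mu(U_k)$.

The product of a truncation of $\psi$ and a radial cutoff gives a function $0\le f\le1$ which equals $1$ on $U_{k+1}$, vanishes outside $U_k$, and satisfies $|\Na f|\le C2^k(1+|\Na\psi|)$. By \eqref{eq:sob},
\[
v_{k+1}\le C4^k(D+v_k)\,v_k^{2/n}.
\]
If the conclusion fails, then $v_k\ge\lim_jv_j>D$ for all $k$. Hence $v_{k+1}\le2C4^kv_k^{1+2/n}$. If $\gamma_0$ is small, this forces $v_k\to0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:count}
Suppose that $M_i$ converges as varifolds, in an open set $U$, to $\RR^n\times\{0\}$ with multiplicity $m$, and that $\int_{M_i\cap U}H$ is bounded. Let $\Pi$ be the projection to $\RR^n$, and let $0\le\xi\in C^1_c(U)$. Then the functions
\[
u_i(y)=\sum_{x\in M_i\cap\Pi^{-1}(y)}\xi(x)
\]
converge in measure to $m\,\xi(\cdot,0)$.
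\end{lem}

\begin{proof}
By the area formula, $u_i\,dy=\Pi_\#(\xi|\langle\nu,e_{n+1}\rangle|\,\mu_i)$. So $u_i\to m\xi(\cdot,0)$ weakly.

Apply the first variation formula to the fields $\xi\,(Y\circ\Pi)$, where $Y$ is a vector field on $\RR^n$. We have $\dv_M(Y\circ\Pi)=\dv Y-\langle DY(\Pi\nu),\Pi\nu\rangle$, and $\int\xi|\Pi\nu|^2\,d\mu_i\to0$. Therefore
\[
\Na u_i=\dv X_i+b_i,
\]
where $X_i$ and $b_i$ are measures supported in a fixed compact set, the mass of $X_i$ tends to zero, and the mass of $b_i$ is bounded.

Thus $u_i=\Delta^{-1}\dv\dv X_i+\Delta^{-1}\dv b_i$. The first term tends to zero as a distribution. It also tends to zero in measure, by the weak $(1,1)$ estimate for Calder\'on--Zygmund operators. The second term is the convolution of $b_i$ with a multiple of $y/|y|^n$, so it is precompact in $L^1_{\rm loc}$. Its only possible limit is the weak limit of $u_i$.
\end{proof}

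\begin{lem}\label{lem:book}
Suppose that $M_i\to W$ as varifolds near $x$, that $\int H^2\to0$ near $x$, and that $\limsup_i\int_{B_r(x)}|A|^2\le Cr^{n-2}$ for all small $r$. Then no tangent cone of $W$ at $x$ is a book.
\end{lem}

\begin{proof}
By a diagonal argument we may assume that $W$ itself is a book, and that $\int_{B_5}|A|^2\le C$. Write points as $(y,z)\in\RR^{n-1}\times\RR^2$, where $\RR^{n-1}$ is the axis. Let $\mathcal V$ be the finite set of unit normals to the pages. Two of the pages have linearly independent unit directions $z_1,z_2\in\RR^2$.

For $|y|<1$, let $\Gamma_{i,y}$ be the slice of $M_i$ by the disk $\{y\}\times\{|z|<3\}$. By varifold convergence, $\int_{B_4}\dist(\nu,\mathcal V)\,d\mu_i\to0$. By Sard's theorem and the coarea formula, for a set of $y$ of at least half the measure, $\Gamma_{i,y}$ is a smooth properly embedded curve with
\begin{equation}\label{eq:slice}
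\int_{\Gamma_{i,y}}|A|^2\le C,\qquad\int_{\Gamma_{i,y}}\dist(\nu,\mathcal V)\le o(1).
\end{equation}

Next apply Lemma \ref{lem:count} near each of the two pages. The points of $M_i$ whose position or normal is not close to that of the page have vanishing area. So, for all $y$ outside a set of measure $o(1)$ and for $j=1,2$, the curve $\Gamma_{i,y}$ contains a point within $o(1)$ of the segment $[\frac12,1]z_j$, at which $\nu$ is within $o(1)$ of a normal to the $j$-th page. Fix $y=y_i$ with all these properties.

By the first bound in \eqref{eq:slice}, $\nu$ is uniformly $\frac12$-H\"older in arclength along $\Gamma_{i,y}$. The tangent line of the curve is orthogonal to $\nu$. So the component through the $j$-th point is almost straight, and does not close up, for a definite length. The second bound then forces $\dist(\nu,\mathcal V)\to0$ uniformly on this component.

Since $\mathcal V$ is finite, $\nu$ stays within $o(1)$ of its initial value. Thus the component converges in $C^1$ to the diameter with direction $z_j$. For large $i$ the two components cross transversally. This is impossible, because $\Gamma_{i,y}$ is embedded.
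\end{proof}

\end{document}
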